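\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,algorithm,algorithmic}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\acc}{acc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}
\title{Robust Community Detection\\ Without Paying for the Number of Communities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a nearly-linear time algorithm for weak recovery in the symmetric stochastic block model. It works everywhere above the Kesten--Stigum threshold, even after an adversary rewires a constant fraction of the vertices. The tolerated fraction, the advantage over guessing and the number of passes over the graph depend \emph{neither on the number of communities $k\le n^{4/5}$ nor on the average degree}.

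Robust recovery at the threshold was previously known for two communities, and for a fixed number of communities at fixed degree. For growing $k$, our robustness guarantee is new even among polynomial time algorithms, and our running time is new even without an adversary.

The algorithm solves a semidefinite program whose solution is a soft projection onto an outlier eigenspace. It stores this projection as a low degree polynomial and rounds it to a partition without finding a basis for it. To analyze the program at constant degree, we use an interpolation argument for a log-determinant potential in place of the trace method.
\end{abstract}

\section{Introduction}

The standard way to split a network into $k$ communities is to compute $k$ eigenvectors and cluster the resulting embedding. On random networks, refinements of this method succeed down to a sharp threshold, named after Kesten and Stigum. They have two weaknesses: their cost grows with $k$, and a few badly behaved vertices can change the eigenvectors completely. The known remedies for the second weakness reach the threshold only when $k$ is a constant. This leaves the following question open.

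\begin{quote}
\emph{Can many communities be recovered at the Kesten--Stigum threshold, robustly and in nearly-linear time?}
\end{quote}

We prove that they can. Our algorithm makes $O(\log^4 n)$ passes over the graph, whether there are two communities or $n^{4/5}$, and it tolerates the same fraction of corrupted vertices in both cases.

\subsection{Motivation: block models with corrupted vertices}

We work in the symmetric block model, with the node corruptions studied by Liu and Moitra \cite{LM22}.

\begin{definition}[Corrupted block model]
Let $\sigma:[n]\to[k]$ split the vertices into $k$ communities of equal size, and write $u\sim v$ if $\sigma_u=\sigma_v$. Given $d>0$ and $\lambda\in[-\frac1{k-1},1]$, the graph $G$ contains each pair $u\ne v$ independently with probability
\[
P_{uv}=\frac dn\Big(1+\lambda\big(k\cdot 1[u\sim v]-1\big)\Big).
\]
A \emph{$\delta$-corruption} of $G$ is a graph $\tilde G$ that agrees with $G$ on all pairs disjoint from some set $B$ of at most $\delta n$ vertices. Both $B$ and $\tilde G$ may depend on $G$ and $\sigma$. The \emph{accuracy} $\acc(\hat\sigma)$ of $\hat\sigma:[n]\to[k]$ is the fraction of vertices on which $\hat\sigma$ agrees with $\sigma$, maximized over permutations of the labels.
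\end{definition}

Every labeling has accuracy at least $1/k$, and \emph{weak recovery} asks for $1/k+\Omega(1)$. The Kesten--Stigum threshold is $d\lambda^2=1$. Below it, weak recovery is impossible for $k=2$ \cite{MNS15}. Low degree lower bounds indicate that it is computationally hard there for $\lambda>0$ and all $k\le n^{1/2-\Omega(1)}$ \cite{CMSW25}.

The adversary has more room as the parameters grow. For large $k$, a constant $\delta$ lets it take over many whole communities. For large $d$, it controls about $\delta dn$ edges, while the entire signal near the threshold is an excess of about $\sqrt d\,n$ edges inside communities.

\subsection{A first attempt: outliers of the Bethe Hessian}

For fixed $k$ and $d$, the communities produce negative eigenvalues of the \emph{Bethe Hessian}, a regularized graph Laplacian \cite{SKZ14,MRW24}. One can therefore try to remove suspicious vertices, compute the negative eigenspace, and cluster its rows.

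Each step is too slow in our setting. Removing one vertex per eigenvector computation takes quadratic time. A basis for the eigenspace has about $nk$ entries, which can far exceed the size of the graph, and comparing each vertex with $k$ centers costs as much. There is also an analytic obstacle: at constant degree, the available analyses of the Bethe Hessian do not reach polynomially many communities.

\subsection{Main result: from an implicit projection to a partition}

It turns out that no basis is needed. All three steps can be carried out by applying low degree polynomials of sparse-plus-rank-one matrices to a polylogarithmic number of vectors.

\begin{theorem}[Robust recovery in nearly-linear time]\label{thm:main}
For every $\epsilon>0$ there are $\delta,c>0$ and a randomized algorithm with the following property. Let $n$ be sufficiently large in terms of $\epsilon$, and suppose that
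\[
2\le k\le n^{4/5},\qquad d\lambda^2\ge1+\epsilon,\qquad \max_{u,v}P_{uv}\le 1/\log n .
\]
Given $k,d,\lambda$ and any $\delta$-corruption of $G$ with $m$ edges, the algorithm uses $O((m+n)\log^4n)$ arithmetic operations and returns $\hat\sigma$ with
\[
\E\acc(\hat\sigma)\ge 1/k+c .
\]
Moreover, $\acc(\hat\sigma)\ge 1/k+c$ with probability $1-O(1/k)-o(1)$. All constants depend only on $\epsilon$.
\end{theorem}

In particular, the guarantee holds with high probability whenever $k\to\infty$. The theorem also covers independent uniform labels. These differ from a balanced labeling on $O(\sqrt{nk})=o(n)$ vertices in expectation, and we may count those vertices as corrupted. We treat only the symmetric model with known parameters, and we do not claim that $c$ is optimal.

\subsection{Related work}

The threshold was predicted in \cite{DKMZ11} and attained for fixed $k$ in \cite{Mas14,MNS18,BLM15,AS18}, in some cases in nearly-linear time. Stephan and Zhu \cite{SZ25} analyze the Bethe Hessian for up to polylogarithmically many communities. Chin, Mossel, Sohn and Wein \cite{CMSW25} attain the threshold in polynomial time for growing $k$, in a wider range than ours, and go below it when $k\gg\sqrt n$. None of these results allows a constant fraction of corruptions.

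At fixed degree, robust recovery at the threshold is due to Ding, d'Orsi, Nasser and Steurer \cite{DdNS21} for $k=2$, and to Mohanty, Raghavendra and Wu \cite{MRW24} for general models with fixed $k$. Hopkins, Hua, Mohanty, Rajaraman and Steurer \cite{HHMRS26} recently obtained nearly-linear time and optimal accuracy for $k=2$ and fixed $d$. In all of these results, the tolerated fraction depends on the model. Ding, d'Orsi, Hua and Steurer \cite{DdHS23} make it independent of $d$ for $k=2$, using a sum-of-squares program. For growing $k$, the polynomial time node-robust algorithm of \cite{DHLSS25} has minimax optimal error, but needs a signal well above the threshold.

We use several ideas from this literature. The scheme of bounding a semidefinite program with and without its planted part comes from \cite{MS16}, and its combination with a principal submatrix of small norm from \cite{DdHS23}. Bethe Hessian certificates and witnesses built from walks appear in \cite{FM17,MRW24,HHMRS26}. Deleting rows according to eigenvector mass appears in \cite{AJKSZ22,MRW24,IS25}; we do so in batches, with a trace potential as in \cite{DKKLT22}. Our interpolation follows the method of \cite{FL03}, and is close in spirit to the entropy argument of \cite{BS19} for random regular graphs.

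On the algorithmic side, we apply a spectral projection without computing eigenvectors, using the step polynomial of Frostig, Musco, Musco and Sidford \cite{FMMS16}. We combine it with sketched gradients \cite{AK07} and $\ell_\infty$ steepest descent \cite{KLOS14}. The rounding uses the bit tests of heavy hitter algorithms \cite{CM05}.

\subsection{Paper layout}
\begin{description}
\item Section~\ref{sec:prelim}: Notation and the semidefinite program.
\item Section~\ref{sec:matrix}: Compute an implicit matrix that correlates with the communities.
\item Section~\ref{sec:round}: Round this matrix to a partition and deduce Theorem~\ref{thm:main}.
\item Section~\ref{sec:bethe}: Analyze the program on the uncorrupted graph.
\item Appendices~\ref{app:trim} and \ref{app:solve}: Prove the guarantees of the two numerical subroutines.
\end{description}

\section{Preliminaries}\label{sec:prelim}

\paragraph{Conventions.}
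Hidden constants depend only on $\epsilon$ unless we say otherwise. Terms $o(1)$ are uniform over the parameters allowed in Theorem~\ref{thm:main}, and ``with high probability'' means with probability $1-o(1)$. Real arithmetic and random draws have unit cost. We write $\ip XY=\tr(X^\top Y)$. For $T\subseteq[n]$, the matrix $X_T$ is $X$ with all rows and columns outside $T$ set to zero.

\paragraph{Normalizing the signal.}
The algorithm first keeps each edge independently with probability $(1+\epsilon)/(d\lambda^2)$. Using the same coins on $G$ shows that the result is a $\delta$-corruption of a block model with the same $\lambda$ and a smaller $d$. So we assume that $d\lambda^2=1+\epsilon$, which implies $d>1$. Put
\[
\tau=(1+\epsilon)^{-1/4},\qquad t=\frac{\sgn(\lambda)\,\tau}{\sqrt d},\qquad \mu=\lambda d,\qquad p=\max_{u,v}P_{uv}.
\]
Then $t^2d=\tau^2<1$ and $t\mu=1/\tau>1$. Also $p=o(1)$ and $d/n\le p\le kd/n$. Including its diagonal, the matrix $P$ has row sums $d$ and equals $\frac dn\one\one^\top+\mu\Pi$. Here $\Pi_{uv}=(k\cdot1[u\sim v]-1)/n$ is the projection onto the $(k-1)$-dimensional span of the centered community indicators.

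\paragraph{The Bethe Hessian.}
Let
\[
H=\frac1{1-t^2}\begin{pmatrix}t^2&-t\\-t&t^2\end{pmatrix},\qquad\text{so that}\qquad (I+H)^{-1}=\begin{pmatrix}1&t\\t&1\end{pmatrix},
\]
and let $H^{uv}$ be the $n\times n$ matrix with $H$ in rows and columns $u,v$ and zeros elsewhere. For a graph $F$ with adjacency matrix $A_F$ and diagonal degree matrix $D_F$, define
\[
J(F)=I+\sum_{uv\in F}H^{uv},\qquad M(F)=-J(F)-\frac{td}n\one\one^\top,\qquad N(F)=\frac{A_F-\frac dn\one\one^\top}{\sqrt d}.
\]
Up to scaling, $J(F)$ is the Bethe Hessian. Expanding the definitions gives
\begin{equation}\label{eq:MN}
M(F)=-I+\frac1{1-t^2}\Big(t\sqrt d\,N(F)-t^2D_F+\frac{t^3d}n\one\one^\top\Big).
\end{equation}
If $F$ is a tree, direct multiplication shows that $J(F)^{-1}$ has entries $t^{\dist(u,v)}$. This holds for every $|t|<1$, so $J(F)\succ0$ by continuity from $t=0$.

When the graph is $G$ we omit it from the notation. We also write $W=A-\E A$ and $R=I+D/d$, with diagonal entries $R_u$. Each degree is a sum of independent Bernoulli variables with mean at most $d$, so $\E R_u^j=O(1)$ for every fixed $j$.

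\paragraph{The semidefinite program.}
For $a>0$ and symmetric $Y$, let
\[
\cX_a=\Big\{X:\ 0\preceq X\preceq\frac nkI,\ \ X_{uu}\le a\text{ for all }u\Big\},\qquad \val(Y)=\max_{X\in\cX_1}\ip YX .
\]
The cap $n/k$ forces a solution of large value to spread over $\Omega(k)$ directions. The diagonal constraint limits the influence of a few vertices, as the next lemma shows.

\begin{lemma}[Dropping rows]\label{lem:drop}
Let $U\succ0$ be diagonal, $-U\preceq Y\preceq U$ and $X\succeq0$. For every $T\subseteq[n]$,
\[
|\ip Y{X-X_T}|\le2\Big(\ip UX\sum_{u\notin T}U_{uu}X_{uu}\Big)^{1/2}.
\]
\end{lemma}
\begin{proof}
Write $X=VV^\top$ and split $V=V_1+V_2$ into the rows inside and outside $T$. Then $X-X_T=V_2V^\top+V_1V_2^\top$. Apply Cauchy--Schwarz to both terms, using $\|U^{-1/2}YU^{-1/2}\|\le1$.
\end{proof}

\paragraph{Sketching.}
Let $Y$ have $n$ rows. Multiplying $Y$ by $O(\gamma^{-2}\log n)$ independent Gaussian vectors and averaging the squared entries estimates all squared row norms of $Y$ within a factor $1\pm\gamma$, with probability $1-n^{-5}$. We call this a \emph{$\gamma$-sketch}. We use polylogarithmically many sketches, so all of them succeed with probability $1-O(1/n)$. Every loop is cut off at its stated iteration bound.

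\section{From a corrupted graph to a correlated matrix}\label{sec:matrix}

Our first goal is a matrix $X\in\cX_3$ with $\ip\Pi X=\Omega(n)$. On the uncorrupted graph, every near-maximizer of $\ip MX$ has this property. This is the content of our main probabilistic lemma, which is proved in Section~\ref{sec:bethe}.

\begin{lemma}[The program detects communities]\label{lem:structure}
There are $L\ge1$ and $c_0>0$, depending only on $\epsilon$, such that with high probability:
\begin{enumerate}
\item[(a)] $-LR\preceq N\preceq LR$, $\ -LR\preceq M\preceq LR$, and $\sum_uR_u^8\le Ln$;
\item[(b)] $\ip MX\le\ip\Pi X/\tau+o(n)$ for all $X\in\cX_3$;
\item[(c)] $\val(M)\ge c_0n$.
\end{enumerate}
\end{lemma}

\subsection{Trimming and optimizing without eigenvectors}

To use the lemma on $\tilde G$ we need two subroutines. The first removes vertices until the operator norm is small, so that Lemma~\ref{lem:drop} applies to the corrupted rows that remain. It is analyzed in Appendix~\ref{app:trim}.

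\begin{lemma}[Trimming]\label{lem:trim}
Let $Y$ be symmetric with $\|Y\|\le n$, let $b\ge1$, and suppose that $\|Y_{[n]\setminus B'}\|\le b$ for an unknown set $B'$. With probability $1-O(1/n)$, the procedure $\textsc{trim}(Y,b)$ returns a set $S$ with $\|Y_S\|\le8b$ and $n-|S|\le80|B'|+O(\log n)$. It uses $O(\log^4n)$ products with $Y$ and $O(n\log^4n)$ further operations.
\end{lemma}

The second solves the program at a cost independent of $k$. Its output has the form $\frac nk\big(s(Y-\diag w)^2\big)_T$, where $s$ is a polynomial of degree $O(\log n)$ that approximates a step function. It is analyzed in Appendix~\ref{app:solve}.

\begin{lemma}[Implicit solver]\label{lem:solve}
Fix $\eta\in(0,1)$, let $n$ be large, and let $Y$ be symmetric with $\|Y\|\le1$. With probability $1-O(1/n)$, the procedure $\textsc{solve}(Y,\eta)$ returns a description of $X\in\cX_3$ with $\ip YX\ge\val(Y)-5\eta n$. It uses $O(\log^4n)$ products with $Y$ and $O(n\log^4n)$ further operations. Applying $X$ to a vector takes $O(\log n)$ products with $Y$ and $O(n\log n)$ further operations. The constants depend only on $\eta$.
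\end{lemma}

\subsection{The algorithm}

Algorithm~\ref{alg:embed} runs the two subroutines in turn. The graph $\tilde G[S]$ keeps only the edges inside $S$, and $C_0\ge c_0$ is a sufficiently large constant depending on $\epsilon$.

\begin{algorithm}[h]
\caption{(\textsc{embed}) Implicit community matrix}\label{alg:embed}
{\bf input}: graph $\tilde G$, parameters $k,d,\lambda,\delta$
\begin{algorithmic}
\STATE $b:=L\delta^{-1/8}$,\quad $S:=\textsc{trim}(N(\tilde G),b)$
\STATE $\tilde M:=M(\tilde G[S])_S$
\STATE {\bf return} $X:=\textsc{solve}\big(\tilde M/(C_0b^2),\ c_0/(20C_0b^2)\big)$
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{thm:embed}
There are $\delta,\alpha\in(0,1)$, depending only on $\epsilon$, such that on any $\delta$-corruption of $G$, Algorithm~\ref{alg:embed} returns $X\in\cX_3$ with $\ip\Pi X\ge\alpha n$ with high probability. It takes $O((m+n)\log^4n)$ operations, and $X$ can be applied to a vector in $O((m+n)\log n)$ operations.
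\end{theorem}
\begin{proof}
Assume the conclusions of Lemma~\ref{lem:structure}, which concern $G$ alone. Until we fix $\delta$, hidden constants do not depend on it.

Let $B'=B\cup\{u:R_u>\delta^{-1/8}\}$. By (a), $|B'|\le(1+L)\delta n$. Outside $B'$ the matrices $N(\tilde G)$ and $N$ agree, and by (a) this submatrix has norm at most $b$. Lemma~\ref{lem:trim} therefore gives $\|N(\tilde G)_S\|\le8b$, and the set $T=S\setminus B$ misses $O(\delta n)$ vertices.

Each edge of $\tilde G[S]$ gives an entry of $N(\tilde G)_S$ of size at least $1/(2\sqrt d)$. Every row has norm at most $8b$, so all degrees in $\tilde G[S]$ are at most $256b^2d$. By \eqref{eq:MN}, $\|\tilde M\|\le C_0b^2=O(\delta^{-1/4})$.

We claim that
\begin{equation}\label{eq:transfer}
|\ip{\tilde M}X-\ip MX|=O(\delta^{1/4}n)\qquad\text{for all }X\in\cX_3 .
\end{equation}
Cauchy--Schwarz and (a) give $\sum_{u\notin T}R_u=O(\sqrt\delta\,n)$. Apply Lemma~\ref{lem:drop} once with $U=C_0b^2I$ and once with $U=LR$:
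\[
|\ip{\tilde M}{X-X_T}|=O(\delta^{-1/4}\sqrt\delta\,n),\qquad |\ip M{X-X_T}|=O(\delta^{1/4}n).
\]
On $T\times T$, the matrices $\tilde M$ and $M$ differ only through the degrees. The total difference in degrees is at most the number of edges of $\tilde G[S]$ that meet $B$, plus the number of edges of $G$ that leave $T$. Hence
\[
|\ip{\tilde M-M}{X_T}|=O(t^2)\Big(b^2d|B|+d\sum_{u\notin T}R_u\Big)=O(\sqrt\delta\,n),
\]
which proves \eqref{eq:transfer}.

Fix $\delta$ so that the error in \eqref{eq:transfer} is at most $c_0n/8$. By (c), $\val(\tilde M)\ge7c_0n/8$. By Lemma~\ref{lem:solve}, the output satisfies $\ip{\tilde M}X\ge5c_0n/8$, and so $\ip MX\ge c_0n/2$. Now (b) gives $\ip\Pi X\ge\tau c_0n/3$. The running times follow because a product with $N(\tilde G)$ or $\tilde M$ costs $O(m+n)$.
\end{proof}

\section{From a correlated matrix to a partition}\label{sec:round}

A natural way to round $X$ is to choose about $k$ random pivots and assign each vertex $v$ to the pivot $u$ with the largest entry $X_{vu}$. Reading these entries would take about $k$ products with $X$. However, for a constant fraction of the vertices, one pivot carries most of the squared mass among those entries. The index of that pivot can be read off one bit at a time, for all vertices at once.

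Algorithm~\ref{alg:round} does this when $k$ is at least a large constant $k_0=k_0(\alpha)$. For smaller $k$, a single column of $X$ suffices. We name the labels $0,\dots,k-1$ and put $C_\alpha=1+24/\alpha^2$.

\begin{algorithm}[h]
\caption{(\textsc{round}) Rounding an implicit matrix}\label{alg:round}
{\bf input}: a routine that applies $X$, parameters $k,\alpha$
\begin{algorithmic}
\IF{$k<k_0$}
\STATE draw a uniform vertex $u$ and set $x:=Xe_u/3$
\STATE label each $v$ by $1$ with probability $(1+x_v)/2$, and by $0$ otherwise
\ELSE
\STATE $r:=\lfloor k/(2C_\alpha)\rfloor$; draw independent uniform pivots $u_0,\dots,u_{r-1}$
\FOR{$j=1,\dots,\lceil\log_2r\rceil$}
\STATE for $\beta=0,1$, estimate $\sum_{i:\ \mathrm{bit}_j(i)=\beta}X_{vu_i}^2$ for all $v$ by a $0.1$-sketch
\STATE set bit $j$ of the label of each $v$ to the $\beta$ with the larger estimate
\ENDFOR
\ENDIF
\STATE {\bf return} the labels $\hat\sigma$
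\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{thm:round}
Let $X\in\cX_3$ satisfy $\ip\Pi X\ge\alpha n$. Algorithm~\ref{alg:round} applies $X$ to $O(\log^2n)$ vectors and returns $\hat\sigma$ with $\E\acc(\hat\sigma)\ge1/k+c$. Moreover, $\acc(\hat\sigma)\ge1/k+c$ with probability $1-O(1/k)$. Here $c>0$ and the hidden constants depend only on $\alpha$.
\end{theorem}
\begin{proof}
Suppose first that $k<k_0$, in which case the probability bound is vacuous. We have $x\in[-1,1]^n$ and
\[
\E\|\Pi x\|^2=\frac{\|\Pi X\|_F^2}{9n}\ge\frac{\ip\Pi X^2}{9n\|\Pi\|_F^2}\ge\frac{\alpha^2n}{9k}.
\]
Let $m_+$ and $m_-$ be the largest and smallest averages of $x$ over a community. The quantity $\|\Pi x\|^2/n$ is the variance of these $k$ averages, so it is at most $m_+-m_-$. Match labels $1$ and $0$ to two distinct communities attaining $m_+$ and $m_-$. This gives expected accuracy at least $1/k+\E(m_+-m_-)/(2k)\ge1/k+\alpha^2/(18k_0^2)$.

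Now let $k\ge k_0\ge2C_\alpha$. Define $\Gamma(u)=\{v\sim u:X_{uv}\ge\alpha/2\}$. Since $\one^\top X\one\ge0$, the hypothesis gives $\sum_{u\sim v}X_{uv}\ge\alpha n^2/k$. This sum has $n^2/k$ terms, each at most $3$, so the average of $|\Gamma(u)|$ is at least $\alpha n/(6k)$.

Say that pivot $i$ \emph{catches} $v$ if $v\in\Gamma(u_i)$, no other pivot lies in the community of $v$, and $\sum_{j\ne i}X_{vu_j}^2<\alpha^2/8$. In every bit test for such a $v$, the side containing $i$ has more than twice the mass of the other side. So $v$ receives label $i$. Pivots that are alone in their communities can be matched to those communities by a single permutation. Hence $n\acc(\hat\sigma)$ is at least the number of caught vertices.

To count them, set
\[
h(v,u')=\min\big\{1,\ 1[v\sim u']+8X_{vu'}^2/\alpha^2\big\},\qquad g(u,u')=\sum_{v\in\Gamma(u)}h(v,u').
\]
If $v\in\Gamma(u_i)$ is not caught by $i$, then $\sum_{j\ne i}h(v,u_j)\ge1$. So the number of caught vertices is at least
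\[
f=\sum_i|\Gamma(u_i)|-\sum_{i\ne j}g(u_i,u_j).
\]
Since $X^2\preceq\frac nkX$, every row of $X$ has squared norm at most $3n/k$. Thus the row and column sums of $h$ are at most $C_\alpha n/k$, and
\[
\E f\ge r\Big(1-\frac{rC_\alpha}k\Big)\E|\Gamma(u_0)|\ge\frac{\alpha n}{48C_\alpha}.
\]
Also $0\le g\le n/k$, and the average of $g$ over either argument is at most $C_\alpha n/k^2$. In the variance of $\sum_{i\ne j}g(u_i,u_j)$, pairs of terms sharing both indices therefore contribute $O(r^2n^2/k^3)$, and pairs sharing one index contribute $O(r^3n^2/k^4)$. The first sum in $f$ has variance at most $rn^2/k^2$. So $\mathrm{Var}f=O(n^2/k)$.

By Chebyshev's inequality, $\acc(\hat\sigma)\ge\alpha/(96C_\alpha)$ with probability $1-O(1/k)$. Accuracy is never below $1/k$, so both claims follow when $k_0$ is large enough.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Normalize the signal as in Section~\ref{sec:prelim}, run Algorithms~\ref{alg:embed} and \ref{alg:round}, and apply Theorems~\ref{thm:embed} and \ref{thm:round}. If the first algorithm fails, the accuracy is still at least $1/k$.
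\end{proof}

\section{Analyzing the program on the uncorrupted graph}\label{sec:bethe}

It remains to prove Lemma~\ref{lem:structure}. Section~\ref{sub:large} proves (a), and proves (b) when $d$ exceeds a constant $d_0$. Section~\ref{sub:small} proves (b) for $d\le d_0$, and Section~\ref{sub:witness} proves (c).

Since $M=\Pi/\tau-(J+tP)$ and $P-\E A$ is diagonal with entries at most $p$, part (b) follows once we show that
\[
\nu(G):=\max\big\{-\ip{J(G)+t\,\E A}X:\ X\succeq0,\ X_{uu}\le1\text{ for all }u\big\}
\]
is $o(n)$ with high probability. Note that $\nu\ge0$.

\subsection{Norm bounds and large degrees}\label{sub:large}

For $|\theta|<1$, define $K_\theta$ by
\[
(K_\theta)_{uv}=-\frac{\theta W_{uv}}{1-\theta^2W_{uv}^2}\quad(u\ne v),\qquad (K_\theta)_{uu}=1+\sum_v\frac{\theta^2W_{uv}^2}{1-\theta^2W_{uv}^2}.
\]
The matrix $W/\sqrt d$ has independent centered entries of size at most $1/\sqrt d$. Their variances are at most $k/n$ and sum to at most $1$ in each row. For such matrices, Benaych-Georges, Bordenave and Knowles bound the nonbacktracking spectral radius. With their Ihara--Bass formula, the bound reads as follows.

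\begin{fact}[{\cite[Theorem 2.5 and Lemma 4.1]{BBK20}}]\label{fact:bbk}
There are universal $C,c'>0$ such that for $1\le q\le\min\{\sqrt d,\,n^{1/10}k^{-1/9}\}$ and $\rho>1$, with probability at least $1-Cn^{3-c'q\log\rho}$, the matrix $K_\theta$ is nonsingular for all $|\theta|\le1/(\rho\sqrt d)$.
\end{fact}

Because $K_0=I$, these matrices are then positive definite. Our assumption on $k$ gives $n^{1/10}k^{-1/9}\ge n^{1/90}$.

\begin{proof}[Proof of Lemma~\ref{lem:structure}(a)]
Take $q=1$ and a constant $\rho\ge2$ for which the failure probability is $O(n^{-10})$. Let $\theta=\pm1/(\rho\sqrt d)$, so that $|\theta|\le1/2$. The matrix $K_\theta-I+\theta W$ has off-diagonal entries of size at most $\frac23\theta^2W_{uv}^2$ and diagonal entries at most $\frac43\theta^2\sum_vW_{uv}^2$. Since $\sum_vW_{uv}^2\le dR_u$, diagonal dominance gives
\[
\theta W\preceq K_\theta+\theta W\preceq I+2\theta^2dR\preceq2R.
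\]
Thus $\pm W/\sqrt d\preceq2\rho R$. The matrix $N-W/\sqrt d$ has norm at most $(|\mu|+p)/\sqrt d=O(1)$. This proves the bound on $N$, and \eqref{eq:MN} gives the bound on $M$. For later use, both hold with probability $1-O(n^{-10})$.

The sum $\sum_uR_u^8$ has mean $O(n)$. Adding an edge $uv$ changes it by $O(R_u^7+R_v^7)/d$, so its variance is $O(n)$ by the Efron--Stein inequality. Chebyshev's inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:structure}(b) for $d\ge d_0$]
Take $\rho=1/\tau$, a constant $q\ge1$ with $c'q\log\rho\ge4$, and $d_0=q^2$. Then $K_t\succ0$ with high probability. For $|w|\le1$, the functions $tw/(1-t^2w^2)$ and $t^2w^2/(1-t^2w^2)$ have derivatives $t+O(t^2|w|)$ and $O(t^2|w|)$. Compare their values at $W_{uv}=A_{uv}-P_{uv}$ and at $A_{uv}$. This shows that the absolute values of the entries of $K_t-(J+t\,\E A)$ sum to
\[
O(t^2)\sum_{u\ne v}P_{uv}(A_{uv}+P_{uv}).
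\]
This quantity has expectation $O(pn)=o(n)$, and it bounds $\nu(G)$ whenever $K_t\succ0$.
\end{proof}

\subsection{Bounded degrees by interpolation}\label{sub:small}

Now let $d\le d_0$. We regularize the program by $\log\det X$ and bound its value from above by adding edges one at a time. We then construct a matrix $X_0$ that nearly attains the bound. If $\nu$ were of order $n$, adding a small multiple of its maximizer to $X_0$ would exceed the bound.

For $s\in[0,1]$, let $G_s$ be the multigraph with independent $\mathrm{Poisson}(sP_{uv})$ multiplicities for $u<v$. One can couple $G_1$ and $G$ so that they differ in $O(\sum P_{uv}^2)=o(n)$ edges in expectation, and each edge changes $\nu$ by $O(1)$. By Markov's inequality, it suffices to prove that $\E\nu(G_1)=o(n)$.

Write $X[uv]$ for the $2\times2$ principal submatrix of $X$ on $u,v$, and put
\[
\bar m=\sum_{u<v}P_{uv},\qquad Q(X)=\sum_{u<v}P_{uv}\|X[uv]-I\|_F^2 .
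\]
For a multigraph $F$ and a constant $C_1$, define
\[
\Phi_s(F)=\max_{X\succ0,\ X_{uu}\le3}\Big\{\log\det X+n-\ip{J(F)+st\,\E A}X-sC_1Q(X)\Big\}.
\]

\begin{lemma}[Upper bound]\label{lem:upper}
If $C_1$ is a sufficiently large constant, then $\E\Phi_1(G_1)\le\bar m\log(1-t^2)$.
\end{lemma}
\begin{proof}
The objective is $\log\det$ plus a concave function, so it has a unique maximizer $X$. By first order optimality, its value at any feasible $X'$ is at most $\Phi_s(F)-\mathcal D(X'\|X)$, where
\[
\mathcal D(X'\|X)=\tr(X^{-1}X'-I)-\log\det(X^{-1}X').
\]
This is twice the relative entropy between centered Gaussians with covariances $X'$ and $X$, so it does not increase on passing to marginals. With $Y=X[uv]$, we obtain
\[
\Phi_s(F+uv)-\Phi_s(F)\le\sup_{Z\succ0,\ Z_{11},Z_{22}\le3}\big\{-\ip HZ-\mathcal D(Z\|Y)\big\}.
\]
We claim that the right side is at most
\begin{equation}\label{eq:increment}
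\log(1-t^2)+2tX_{uv}+C_1\|Y-I\|_F^2 .
\end{equation}
Suppose that $\|Y-I\|_F\le1/4$. Since $H\succeq-I/2$, we have $Y^{-1}+H\succeq0.3I$, and the supremum over all $Z\succ0$ is $-\log\det(I+YH)$. At $Y=I$, this function equals $\log(1-t^2)$ and has gradient $(I+H)^{-1}-I$. Its second derivatives are bounded in the region under consideration, so Taylor's theorem gives \eqref{eq:increment}. If instead $\|Y-I\|_F>1/4$, then the supremum is at most $O(1)$ and the first two terms of \eqref{eq:increment} have size $O(1)$. A large $C_1$ covers this case too.

Because the maximizer is unique, $\partial_s\Phi_s(F)=-2t\sum_{u<v}P_{uv}X_{uv}-C_1Q(X)$. For fixed $n$, this derivative and the edge increments are bounded, so we may differentiate the Poisson expectation:
\[
\frac{d}{ds}\E\Phi_s(G_s)=\E\Big[\partial_s\Phi_s(G_s)+\sum_{u<v}P_{uv}\big(\Phi_s(G_s+uv)-\Phi_s(G_s)\big)\Big]\le\bar m\log(1-t^2).
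\]
Finally, $\Phi_0(G_0)=\max\{\log\det X+n-\tr X\}=0$.
\end{proof}

The matching construction is where we use $t^2d<1$.

\begin{lemma}[A nearly optimal matrix]\label{lem:lower}
For every fixed $\zeta>0$ there is a matrix $X_0\succ0$, depending on $G_1$ and with diagonal entries at most $2$, such that $\E Q(X_0)\le\zeta n+o(n)$ and
\[
\E\big[\log\det X_0+n-\ip{J(G_1)+t\,\E A}{X_0}\big]\ge\bar m\log(1-t^2)-\zeta n-o(n).
\]
\end{lemma}
\begin{proof}
Let $\Delta$ and $\Lambda\ge2$ be constants, to be chosen at the end. Define
\[
\chi(x)=\frac1{\max\{x,1/\Lambda\}},\qquad\psi(x)=\log\chi(x)+1-x\chi(x),
\]
so that $\psi'=-\chi$ and $\psi(1)=0$. For $\theta$ between $0$ and $t$, write $J_\theta$ and $H_\theta$ for $J$ and $H$ with $\theta$ in place of $t$. On graphs of maximum degree at most $\Delta$, the spectra of all $J_\theta$ lie in one bounded interval. Choose a polynomial within $1/\Lambda$ of $\chi$ on this interval, and let $\ell$ be its degree.

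Obtain $F$ from $G_1$ by deleting each edge that meets a vertex of degree above $\Delta$ or lies on a cycle of length at most $2\ell+3$. Parallel edges count as cycles. The expected number of $j$-cycles is at most $nd^{j-1}p=o(n)$, so we delete $O(n/\Delta)+o(n)$ edges in expectation. Set $X^\theta=\chi(J_\theta(F))$ and $X_0=X^t$.

We estimate entries of $X^\theta$ by comparison with trees. Let $\omega_u=\sum_\gamma t^{2|\gamma|}$, summed over the self-avoiding paths $\gamma$ of $G_1$ that start at $u$. Then $\omega_u\ge1$ and $\E\omega_u\le\sum_j(t^2d)^j=O(1)$. The vertices within distance $\ell+1$ of $u$ induce a tree $T$ in $F$. The chosen polynomial has the same $u$-th row at $J_\theta(F)$ and at $J_\theta(T)$. Hence $X^\theta_{uv}$ is within $2/\Lambda$ of $\chi(J_\theta(T))_{uv}$ for $v\in T$. Moreover $J_\theta(T)\succ0$, so
\[
0\preceq J_\theta(T)^{-1}-\chi(J_\theta(T))\preceq J_\theta(T)^{-2}/\Lambda .
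\]
The inverse has entries $\theta^{\dist(u,v)}$, so $(J_\theta(T)^{-2})_{vv}\le\omega_v$. For $u$ and $v$ equal or adjacent in $F$, it follows that
\begin{equation}\label{eq:local}
|X^\theta_{uv}-\theta^{\dist(u,v)}|\le2(\omega_u+\omega_v)/\Lambda,\qquad X^\theta_{uu}\le1+2/\Lambda\le2 .
\end{equation}
In other words, $X^\theta[uv]$ is close to $(I+H_\theta)^{-1}$ on each edge. Since $\det(I+H_\theta)=1/(1-\theta^2)$, writing $|F|$ for the number of edges gives
\[
\frac d{d\theta}\tr\psi(J_\theta(F))=-\sum_{uv\in F}\ip{\partial_\theta H_\theta}{X^\theta[uv]}=|F|\frac d{d\theta}\log(1-\theta^2)+O\Big(\frac\Delta\Lambda\sum_u\omega_u\Big).
\]
Integrate from $0$ to $t$ and use $\E|F|\le\bar m$:
\[
\E\big[\log\det X_0+n-\ip{J(F)}{X_0}\big]\ge\bar m\log(1-t^2)-O(\Delta n/\Lambda).
\]
Each deleted edge changes $\ip{J}{X_0}$ by $O(1)$. As $\|X_0\|_F\le\Lambda\sqrt n$ and $\|\E A\|_F^2\le ndp$, we have $|\ip{\E A}{X_0}|=o(n)$. By \eqref{eq:local},
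\[
\E Q(X_0)\le d\sum_u\E|(X_0)_{uu}-1|+p\Lambda^2n=O(n/\Lambda)+o(n).
\]
Choosing first $\Delta$ and then $\Lambda$ large enough proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:structure}(b) for $d\le d_0$]
Fix $a\in(0,1)$. Take $X_0$ from Lemma~\ref{lem:lower} with $\zeta=a^2$, and let $X$ attain $\nu(G_1)$. The matrix $X_0+aX$ is feasible for $\Phi_1(G_1)$. It satisfies $\log\det(X_0+aX)\ge\log\det X_0$ and $Q(X_0+aX)\le2Q(X_0)+4a^2dn$. Therefore
\[
\E\Phi_1(G_1)\ge\bar m\log(1-t^2)+a\,\E\nu(G_1)-O(a^2n)-o(n).
\]
Lemma~\ref{lem:upper} gives $\E\nu(G_1)\le O(an)+o(n)$. Since $a$ is arbitrary, $\E\nu(G_1)=o(n)$.
\end{proof}

\subsection{A solution of large value}\label{sub:witness}

This subsection applies to every $d$. Let $z_u\in\R^k$ be the unit vector proportional to $e_{\sigma_u}-\one/k$. Then
\[
\sum_uz_u=0,\qquad\sum_vP_{uv}z_v=\mu z_u,\qquad\sum_{u,v}\ip{z_u}{z_v}^2=\frac{n^2}{k-1}.
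\]
Here a \emph{path} is a self-avoiding path in the complete graph, possibly of length zero. Let $W_\gamma$ be the product of the entries of $W$ along $\gamma$, and let $z_\gamma$ be the vector $z_v$ at its last vertex $v$. For a constant $\ell$, define
\[
y_u=\sum_{\gamma\text{ from }u,\ |\gamma|\le\ell}t^{|\gamma|}W_\gamma z_\gamma,\qquad X^*_{uv}=\ip{y_u}{y_v}.
\]
We show that $X^*$ has large value, and then truncate it to make it feasible.

\begin{lemma}\label{lem:mean}
If $\ell$ is a sufficiently large constant, then $\E\ip M{X^*}\ge(1/\tau-1)n/2$ for large $n$.
\end{lemma}
\begin{proof}
Products $W_\gamma$ over different edge sets are orthogonal, and two paths with the same nonempty edge set are equal or reverses of each other. The sum of $\E W_\gamma^2$ over paths of length $j\le\ell$ from $u$ is at most $d^j$. It is at least $((d-(\ell+1)p)(1-p))^j=(1-o(1))d^j$, even if one other vertex is forbidden. If the last vertex is prescribed and $j\ge1$, the sum is at most $d^{j-1}p$. With $S_j=\sum_{i=0}^j\tau^{2i}$, we get
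\begin{equation}\label{eq:second}
\E\|y_u\|^2=S_\ell+o(1),\qquad\E\ip{y_u}{y_v}=\ip{z_u}{z_v}+O(p/d)\quad(u\ne v).
\end{equation}

Fix $u\ne v$ and put $\xi=\ip{z_u}{z_v}$. A path from $u$ can use the edge $uv$ only as its first step. Hence
\[
y_u=a_u+tW_{uv}b_v,\qquad y_v=a_v+tW_{uv}b_u .
\]
Here $a_u$ sums over the paths from $u$ that do not use $uv$, and $b_u$ sums over the paths from $u$ of length at most $\ell-1$ that avoid $v$. The vectors $a_v$ and $b_v$ are defined symmetrically. All four are independent of $A_{uv}$. By orthogonality,
\begin{gather*}
\E\|a_u\|^2=S_\ell+o(1),\qquad\E\|b_u\|^2=\E\ip{a_u}{b_u}=S_{\ell-1}+o(1),\\
\E\ip{a_u}{b_v}=\E\ip{b_u}{b_v}=\xi,\qquad\E\ip{a_u}{a_v}=\xi+O(p/d).
\end{gather*}
When $A_{uv}=1$ we have $W_{uv}=1-o(1)$, so
\begin{align*}
\E[\|y_u\|^2\mid A_{uv}=1]&=S_\ell+2t\xi+t^2S_{\ell-1}+o(1),\\
\E[\ip{y_u}{y_v}\mid A_{uv}=1]&=(1+t^2)\xi+2tS_{\ell-1}+o(|t|).
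\end{align*}
Substituting these into the definition of $H$, with $S_\ell=S_{\ell-1}+\tau^{2\ell}$, gives
\[
\E[\ip{H^{uv}}{X^*}\mid A_{uv}=1]=-2t^2S_{\ell-1}-2t\xi+\frac{2t^2\tau^{2\ell}}{1-t^2}+o(t^2).
\]
We multiply by $P_{uv}$ and sum over $u<v$. We have $2\sum_{u<v}P_{uv}=nd-\tr P$ and $2\sum_{u<v}P_{uv}\ip{z_u}{z_v}=n\mu-\tr P$, where $\tr P=o(n)$. Since $S_\ell-\tau^2S_{\ell-1}=1$ and $t\mu=1/\tau$,
\[
\E\ip J{X^*}=n\Big(1-\frac1\tau+\frac{\tau^{2\ell+2}}{1-t^2}+o(1)\Big).
\]
Finally, \eqref{eq:second} and $\sum_uz_u=0$ give $\frac{|t|d}n\E\,\one^\top X^*\one=O(\sqrt d+np)=o(n)$. The claim follows for large $\ell$.
\end{proof}

\begin{lemma}\label{lem:fourth}
For this $\ell$, $\E\|y_u\|^4=O(1)$ and $\E\|X^*\|_F^2=O(n^2/k)$.
\end{lemma}
\begin{proof}
Expand $\E\ip{y_u}{y_v}^2$ over paths $\gamma_1,\gamma_2$ from $u$ and $\gamma_3,\gamma_4$ from $v$. A term vanishes unless every edge in the union of the four paths is used at least twice. In that case its absolute value is at most $\prod_et^2P_e$, taken over the edges of the union.

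Up to renaming vertices there are $O(1)$ such quadruples. Fix one whose union is connected, and choose a spanning tree rooted at $u$. When we sum over the names of the other vertices, each tree edge contributes at most $t^2d\le1$ and every other edge contributes at most $1$. Taking $v=u$ proves the first claim. It also shows that connected unions contribute $O(n)$ to the sum over all $u$ and $v$.

If the union is disconnected, a nonzero term has $\gamma_1=\gamma_2$ and $\gamma_3=\gamma_4$. The sum of $t^{2|\gamma|}\E W_\gamma^2$ over paths with a given last vertex is at most $S_\ell$. So these terms contribute at most $S_\ell^2\sum_{u,v}\ip{z_u}{z_v}^2=O(n^2/k)$ in total.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:structure}(c)]
Let $\mathcal E$ be the event $-LR\preceq M\preceq LR$. It fails with probability $O(n^{-10})$. Since $\|M\|=O(n)$ always and $\E(\tr X^*)^2=O(n^2)$, its complement contributes $o(1)$ to $\E\ip M{X^*}$.

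For a large constant $\kappa$, let $T=\{u:\|y_u\|^2\le\kappa,\ R_u\le\kappa\}$. Then $\Pr[u\notin T]=O(1/\kappa)$. By H\"older's inequality and Lemma~\ref{lem:fourth},
\[
\E\ip R{X^*}=O(n),\qquad\E\sum_{u\notin T}R_u\|y_u\|^2=O(\kappa^{-1/4}n).
\]
Lemma~\ref{lem:drop} and Cauchy--Schwarz now give $\E[1_{\mathcal E}|\ip M{X^*-X^*_T}|]=O(\kappa^{-1/8}n)$.

Next, obtain $X'$ from $X^*_T$ by capping its eigenvalues at $\kappa^2n/k$. The difference $X^*_T-X'$ is positive semidefinite, is supported on $T$, and has trace at most $k\|X^*\|_F^2/(\kappa^2n)$. On $\mathcal E$ we have $\|M_T\|\le L\kappa$, so $\E[1_{\mathcal E}|\ip M{X^*_T-X'}|]=O(n/\kappa)$.

We have $X'/\kappa^2\in\cX_1$, and $\val(M)\ge0$ always. By Lemma~\ref{lem:mean}, a large enough $\kappa$ gives $\E\val(M)\ge(1/\tau-1)n/(4\kappa^2)$. One edge changes $\val(M)$ by $O(|t|)$, so the Efron--Stein inequality bounds its variance by $O(t^2dn)=O(n)$. Chebyshev's inequality proves (c).
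\end{proof}

\begin{thebibliography}{HHMRS26}\small
\bibitem[AJKSZ22]{AJKSZ22} J. Acharya, A. Jain, G. Kamath, A. T. Suresh, H. Zhang. Robust estimation for random graphs. \emph{COLT}, 2022.
\bibitem[AK07]{AK07} S. Arora, S. Kale. A combinatorial, primal-dual approach to semidefinite programs. \emph{STOC}, 2007.
\bibitem[AS18]{AS18} E. Abbe, C. Sandon. Proof of the achievability conjectures for the general stochastic block model. \emph{Comm. Pure Appl. Math.}, 2018.
\bibitem[BBK20]{BBK20} F. Benaych-Georges, C. Bordenave, A. Knowles. Spectral radii of sparse random matrices. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.}, 2020. arXiv:1704.02945.
\bibitem[BLM15]{BLM15} C. Bordenave, M. Lelarge, L. Massouli\'e. Non-backtracking spectrum of random graphs: community detection and non-regular Ramanujan graphs. \emph{FOCS}, 2015.
\bibitem[BS19]{BS19} \'A. Backhausz, B. Szegedy. On the almost eigenvectors of random regular graphs. \emph{Ann. Probab.}, 2019.
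\bibitem[CM05]{CM05} G. Cormode, S. Muthukrishnan. What's hot and what's not: tracking most frequent items dynamically. \emph{ACM Trans. Database Syst.}, 2005.
\bibitem[CMSW25]{CMSW25} B. Chin, E. Mossel, Y. Sohn, A. S. Wein. Stochastic block models with many communities and the Kesten--Stigum bound. \emph{COLT}, 2025. arXiv:2503.03047.
\bibitem[DdHS23]{DdHS23} J. Ding, T. d'Orsi, Y. Hua, D. Steurer. Reaching Kesten--Stigum threshold in the stochastic block model under node corruptions. \emph{COLT}, 2023. arXiv:2305.10227.
\bibitem[DdNS21]{DdNS21} J. Ding, T. d'Orsi, R. Nasser, D. Steurer. Robust recovery for stochastic block models. \emph{FOCS}, 2021.
\bibitem[DHLSS25]{DHLSS25} J. Ding, Y. Hua, K. Lindberg, D. Steurer, A. Storozhenko. Rate-optimal community detection near the KS threshold via node-robust algorithms. arXiv:2511.16613, 2025.
\bibitem[DKKLT22]{DKKLT22} I. Diakonikolas, D. M. Kane, D. Kongsgaard, J. Li, K. Tian. Clustering mixture models in almost-linear time via list-decodable mean estimation. \emph{STOC}, 2022.
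\bibitem[DKMZ11]{DKMZ11} A. Decelle, F. Krzakala, C. Moore, L. Zdeborov\'a. Asymptotic analysis of the stochastic block model for modular networks and its algorithmic applications. \emph{Phys. Rev. E}, 2011.
\bibitem[FL03]{FL03} S. Franz, M. Leone. Replica bounds for optimization problems and diluted spin systems. \emph{J. Stat. Phys.}, 2003.
\bibitem[FM17]{FM17} Z. Fan, A. Montanari. How well do local algorithms solve semidefinite programs? \emph{STOC}, 2017.
\bibitem[FMMS16]{FMMS16} R. Frostig, C. Musco, C. Musco, A. Sidford. Principal component projection without principal component analysis. \emph{ICML}, 2016. arXiv:1602.06872.
\bibitem[HHMRS26]{HHMRS26} S. B. Hopkins, Y. Hua, S. Mohanty, A. Rajaraman, D. Steurer. Optimal robust community detection. arXiv:2611.25157, 2026.
\bibitem[IS25]{IS25} M. Ivkov, T. Schramm. Fast, robust approximate message passing. \emph{STOC}, 2025.
\bibitem[KLOS14]{KLOS14} J. Kelner, Y. T. Lee, L. Orecchia, A. Sidford. An almost-linear-time algorithm for approximate max flow in undirected graphs, and its multicommodity generalizations. \emph{SODA}, 2014.
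\bibitem[LM22]{LM22} A. Liu, A. Moitra. Minimax rates for robust community detection. \emph{FOCS}, 2022.
\bibitem[Mas14]{Mas14} L. Massouli\'e. Community detection thresholds and the weak Ramanujan property. \emph{STOC}, 2014.
\bibitem[MNS15]{MNS15} E. Mossel, J. Neeman, A. Sly. Reconstruction and estimation in the planted partition model. \emph{Probab. Theory Related Fields}, 2015.
\bibitem[MNS18]{MNS18} E. Mossel, J. Neeman, A. Sly. A proof of the block model threshold conjecture. \emph{Combinatorica}, 2018.
\bibitem[MRW24]{MRW24} S. Mohanty, P. Raghavendra, D. X. Wu. Robust recovery for stochastic block models, simplified and generalized. \emph{STOC}, 2024. arXiv:2402.13921.
\bibitem[MS16]{MS16} A. Montanari, S. Sen. Semidefinite programs on sparse random graphs and their application to community detection. \emph{STOC}, 2016.
\bibitem[SKZ14]{SKZ14} A. Saade, F. Krzakala, L. Zdeborov\'a. Spectral clustering of graphs with the Bethe Hessian. \emph{NIPS}, 2014.
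\bibitem[SZ25]{SZ25} L. Stephan, Y. Zhu. Community detection with the Bethe-Hessian. \emph{COLT}, 2025.
\end{thebibliography}

\appendix

\section{Trimming}\label{app:trim}

The procedure $\textsc{trim}(Y,b)$ sets $r=\lceil\log_4(10n)\rceil$ and $S=[n]$, and repeats the following round.
\begin{enumerate}
\item Apply a $0.1$-sketch to $(Y_S)^r$ to obtain estimates $\tilde y_u$ of $y_u=((Y_S)^{2r})_{uu}$. Let $\tilde\Phi=\sum_u\tilde y_u$.
\item If $\tilde\Phi\le2n(4b)^{2r}$, return $S$.
\item Otherwise, draw vertices without replacement, with probabilities proportional to $\tilde y_u$, until their estimates sum to at least $\tilde\Phi/100$. Remove them from $S$.
\end{enumerate}

\begin{proof}[Proof of Lemma~\ref{lem:trim}]
Let $\Phi(S)=\tr(Y_S)^{2r}=\sum_uy_u$. On termination, $\|Y_S\|^{2r}\le\Phi(S)\le3n(4b)^{2r}\le(8b)^{2r}$.

Suppose that a round replaces $S$ by $S'$. Take an orthonormal eigenbasis $f_i$ of $Y_{S'}$ on the coordinates in $S'$. Jensen's inequality gives $(f_i^\top Y_Sf_i)^{2r}\le f_i^\top(Y_S)^{2r}f_i$. Summing over $i$,
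\[
\Phi(S')\le\sum_{u\in S'}y_u\le(1-1/125)\,\Phi(S).
\]
Initially $\Phi\le n^{2r+1}$, and $\Phi>1$ in every round but the last. So there are $O(\log^2n)$ rounds. Each uses $O(\log^2n)$ products, and its draws take $O(n\log n)$ time.

It remains to count the deletions. In a round that does not stop, $\rho:=\|Y_S\|>4b$. Let $f$ be a unit eigenvector of $Y_S$ whose eigenvalue has absolute value at least $\rho/2$. Split $f=f_1+f_2$ into its parts on $S\setminus B'$ and $S\cap B'$. The eigenvalue equation on $S\setminus B'$ gives $(\rho/2-b)\|f_1\|\le\rho\|f_2\|$, so $\|f_2\|^2\ge1/17$. The other eigenvalues contribute at most $n(\rho/2)^{2r}\le\Phi/10$ to $\Phi$. Hence $\sum_{u\in B'}y_u\ge0.9\,\Phi/17$, and so $\sum_{u\in B'}\tilde y_u\ge0.04\,\tilde\Phi$.

Before any draw of the round, less than $0.01\,\tilde\Phi$ has been removed. Each draw therefore lies in $B'$ with conditional probability at least $1/40$. At most $|B'|$ draws can do so over the whole run. By a Chernoff bound, the total number of draws is at most $80|B'|+O(\log n)$ with probability $1-O(1/n)$.
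\end{proof}

\section{The implicit solver}\label{app:solve}

In this appendix, constants depend only on $\eta$. Put $\omega=\lceil12/\eta\rceil$ and $\gamma=\eta/(10\omega)$. We minimize a smoothed dual of the program over multipliers $w\in[0,\omega]^n$. The smoothing uses the polynomial
\[
p_q(y)=\sum_{i=0}^qy(1-y^2)^i\prod_{j=1}^i\frac{2j-1}{2j}=\frac{\int_0^y(1-x^2)^q\,dx}{\int_0^1(1-x^2)^q\,dx}.
\]
This identity, and the bound $|\sgn(y)-p_q(y)|\le e^{-qy^2}/(|y|\sqrt q)$ for $0<|y|\le1$, are from \cite[Section 5.1]{FMMS16}. Evaluating the sum term by term applies $p_q$ of a matrix to a vector with $2q+1$ products. On the interval $\mathcal I=[-\omega-1,1]$, define
\[
s(x)=\frac12+\frac12\,p_q\Big(\frac{x+\eta/2}{2\omega+4}\Big),\qquad\phi(x)=\int_{-\omega-1}^xs(y)^2\,dy .
\]

\begin{lemma}\label{lem:phi}
For a suitable $q=O(\log n)$ and all $x\in\mathcal I$, we have $0\le s(x)\le1$, $\ 0\le\phi''(x)\le q\,\phi'(x)$, and
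\[
\max\{x,0\}-2n^{-2}\le\phi(x)\le(x+\eta)s(x)^2+n^{-2}.
\]
\end{lemma}
\begin{proof}
On $\mathcal I$, the argument of $p_q$ lies in $[-1/2,1/2]$. By the integral formula, $s$ is increasing with values in $[0,1]$. Choose $q=O(\log n)$ so that $s\le n^{-2}$ for $x\le-\eta$ and $s\ge1-n^{-2}$ for $x\ge0$. The lower bound on $\phi$ is then immediate. For the upper bound, both $\phi(x)$ and $|(x+\eta)s(x)^2|$ are $O(n^{-4})$ when $x\le-\eta$. When $x\ge-\eta$, monotonicity gives $\phi(x)\le\phi(-\eta)+(x+\eta)s(x)^2$.

On $[-3/4,3/4]$, the logarithmic derivative of $(1-x^2)^q$ has size at most $4q$. So for $|y|\le1/2$, integrating over $[y-\frac1{4q},y]$ gives $\int_{-1}^y(1-x^2)^q\,dx\ge(1-y^2)^q/(4eq)$. That is, $p_q'(y)\le11q\,(1+p_q(y))$. Hence $\phi''=2ss'\le\frac{22q}{2\omega+4}s^2\le q\,\phi'$.
\end{proof}

For $w\in[0,\omega]^n$, the matrix $Z=Y-\diag w$ has its spectrum in $\mathcal I$. Define
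\[
X(w)=\frac nk\,s(Z)^2,\qquad x_u=X(w)_{uu},\qquad\xi=\tr X(w),\qquad\Psi(w)=\frac nk\tr\phi(Z)+\sum_uw_u .
\]
Then $\partial\Psi/\partial w_u=1-x_u$. The procedure $\textsc{solve}(Y,\eta)$ sets $w=0$ and $h=1/\lceil3q/\gamma\rceil$, and repeats the following step.
\begin{enumerate}
\item Apply a $\gamma$-sketch to $s(Z)$ to obtain estimates $\tilde x_u$ of $x_u$.
\item Set $\Delta_u=1$ if $\tilde x_u>1$ and $w_u<\omega$. Set $\Delta_u=-1$ if $\tilde x_u<1$ and $w_u>0$. Otherwise set $\Delta_u=0$.
\item If $\sum_u\Delta_u(\tilde x_u-1)\le4\gamma(n+\sum_u\tilde x_u)$, return $X(w)_T$, where $T=\{u:\tilde x_u\le2\}$. Otherwise replace $w$ by $w+h\Delta$.
\end{enumerate}
The entries of $w$ remain multiples of $h$ in $[0,\omega]$.

\begin{proof}[Proof of Lemma~\ref{lem:solve}]
For $X'\in\cX_1$, we have $\ip Y{X'}\le\ip Z{X'}+\sum_uw_u$, and $\ip Z{X'}$ is at most $n/k$ times the sum of the positive eigenvalues of $Z$. With Lemma~\ref{lem:phi}, this gives
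\begin{equation}\label{eq:duality}
\val(Y)-2\le\Psi(w)\le\ip Y{X(w)}+\eta\xi-\sum_uw_u(x_u-1)+1 .
\end{equation}
In particular, $\Psi(w)\le2\omega(n+\xi)$.

\emph{Number of steps.} For $0\le a\le h$, let $Z_a=Z-a\diag\Delta$ have eigenvalues $\lambda_i$, and let $V$ be $\diag\Delta$ written in its eigenbasis. The standard formula for the second derivative of a trace function is
\[
\frac{d^2}{da^2}\tr\phi(Z_a)=\sum_{i,j}V_{ij}^2\,\frac{\phi'(\lambda_i)-\phi'(\lambda_j)}{\lambda_i-\lambda_j},
\]
where the quotient is $\phi''(\lambda_i)$ if $\lambda_i=\lambda_j$. By Lemma~\ref{lem:phi}, each quotient is at most $q(\phi'(\lambda_i)+\phi'(\lambda_j))$. Since $\|V\|\le1$, the sum is at most $2q\tr\phi'(Z_a)$. The eigenvalues of $Z_a$ are within $h$ of those of $Z$, so this is at most $2qe^{qh}\tr\phi'(Z)$. As $qhe^{qh}\le\gamma$, Taylor's theorem gives
\[
\Psi(w+h\Delta)\le\Psi(w)-h\sum_u\Delta_u(x_u-1)+h\gamma\xi .
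\]
If the procedure does not stop, then $\sum_u\Delta_u(x_u-1)\ge4\gamma(1-\gamma)(n+\xi)-\gamma\xi\ge2\gamma(n+\xi)$. So $\Psi$ decreases by at least
\[
h\gamma(n+\xi)\ge h\gamma\max\{n,\Psi(w)/(2\omega)\}.
\]
Since $\Psi\ge0$ and $\Psi(0)=O(n^2)$, there are $O(h^{-1}\log n)=O(\log^2n)$ steps. Each uses $O(\log^2n)$ products.

\emph{Quality of the output.} At termination, let $e=\sum_u\max\{\tilde x_u-1,0\}$. Then $\sum_u\tilde x_u\le n+e$ and $\xi\le2(n+e)$. Checking the cases in the definition of $\Delta_u$ shows that
\[
w_u(\tilde x_u-1)\ge\omega\max\{\tilde x_u-1,0\}-\omega\Delta_u(\tilde x_u-1).
\]
Sum over $u$, and use the stopping rule and $\sum_u|x_u-\tilde x_u|\le\gamma\xi$:
\[
\sum_uw_u(x_u-1)\ge\omega e-10\omega\gamma(n+e)=\omega e-\eta(n+e).
\]
By \eqref{eq:duality}, $\ip Y{X(w)}\ge\val(Y)-3+\omega e-3\eta(n+e)$.

The discarded rows satisfy $\sum_{u\notin T}x_u\le4e$. By Lemma~\ref{lem:drop} with $U=I$, removing them costs at most $2\sqrt{8(n+e)e}\le\eta(n+e)+8e/\eta$. Since $\omega\ge4\eta+8/\eta$,
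\[
\ip Y{X(w)_T}\ge\val(Y)-3-4\eta n\ge\val(Y)-5\eta n .
\]
Finally, $0\preceq X(w)_T\preceq\frac nkI$, and its diagonal entries are at most $2/(1-\gamma)\le3$. It is described by $w$ and $T$, and is applied to a vector by two applications of $s(Z)$.
\end{proof}

\end{document}
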